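\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Z{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\CC{{\mathcal C}}
\newcommand\one{{\mathbf 1}}
\newcommand\la{\lambda}
\newcommand\lac{{\la_{\mathrm c}}}
\newcommand\ga{\gamma}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\|#1\|}

\begin{document}
\title{Oriented percolation and the contact process\\ with large degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $d\ge1$ and probabilities $(p_y)_{y\in\Z^d}$, join $(x,t)$ to $(x+y,t+1)$
with probability $p_y$, independently for all $x$, $y$ and $t$. We show that if
$\sum p_y=\infty$, then there is an infinite oriented path whose bonds have
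bounded length. This answers the truncation question for oriented percolation;
the same holds for the contact process. The proof needs neither a lattice nor any
symmetry. It also shows that on \emph{every} infinite connected $\Delta$-regular
graph the critical infection rate of the contact process is
$\bigl(1+O(\sqrt{\log\Delta/\Delta})\bigr)/\Delta$, with an error term of the best
possible order, and that the same threshold governs the extinction time on finite
regular graphs. The method is to treat crowded clumps of particles as the
particles of a new branching random walk, and to repeat this at every scale.
\end{abstract}

\section{Introduction and results}

Van Enter, de Lima and Valesin~\cite{ELV} and Alves, Hil\'ario, de Lima and
Valesin~\cite{AHLV} studied the following question. Let $p:\Z^d\to[0,1]$, and let
each oriented bond from $(x,t)$ to $(x+y,t+1)$ in $\Z^d\times\Z_+$ be open with
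probability $p_y$, independently of the others. If $\sum_y p_y=\infty$, then every
site has infinitely many open bonds, and percolation is trivial. The
\emph{truncation question} asks whether there must be an $m$ such that percolation
still occurs when all bonds with $|y|>m$ are deleted. The same may be asked of the
contact process in which $x$ infects $x+y$ at rate $p_y$.

A positive answer was given in~\cite{ELV} for $d\ge2$ when the steps are parallel
to the axes and are treated alike in all directions, and in~\cite{AHLV} when $p_y$
does not tend to zero. Bethuelsen and Namugera~\cite{BN} treat truncation of the
contact process under further assumptions on the rates. As far as we know, the
general question has remained open, even for $d=1$. Its unoriented counterpart,
which goes back to Sidoravicius, Surgailis and Vares~\cite{SSV}, was settled for
$d\ge3$ under reflection symmetry by B\"aumler~\cite{Bau}, and very recently in
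general by Hartarsky, Severo and Teixeira~\cite{HST}.

We shall answer the oriented question by proving a result in which the lattice
plays no role. Let $P$ be a stochastic matrix on a countable set $V$, with finitely
many non-zero entries in each row, and let $\la>0$. We consider two models.
In \emph{oriented percolation}, the bond from $(x,t)$ to $(y,t+1)$ is open with
probability $1-e^{-\la P(x,y)}$, and $\theta_x(\la)$ is the probability that an
infinite open path starts at $(x,0)$. In the \emph{contact process}, an infected
site $x$ recovers at rate $1$ and infects $y$ at rate $\la P(x,y)$, and
$\theta_x(\la)$ is the probability that an infection started at $x$ never dies out.

If we ignore the fact that a site holds only one particle, each model becomes a
branching random walk with step distribution $P$. Let $\phi(\la)$ be its survival
probability. For oriented percolation this is the largest solution of
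$\phi=1-e^{-\la\phi}$, and for the contact process it is $\max\{0,1-1/\la\}$.
We write $\norm{M}$ for the supremum of the entries of a non-negative matrix $M$.

\begin{theorem}\label{th_main}
Let $\delta>0$, and let $K\ge\max\{2,1/\delta\}$ be an integer. Suppose that
$\norm{P}\le\delta$, and that $\norm{P^t}\le K/\sqrt t$ for every $t\ge1$. Then, in
both models, for all $\la>0$ and $x\in V$ we have
\[
 \phi(\la)-306\sqrt{\delta\log K}\le\theta_x(\la)\le\phi(\la).
\]
\end{theorem}

The random walk with transition matrix $P$ may be recurrent, and need not be
reversible. We have not tried to optimize the constants, here or below. For
translation invariant models the assumption on $P^t$ is essentially automatic, and
we obtain a bound depending on nothing but the expected degree.

\begin{corollary}\label{c_trunc}
There is an absolute constant $C$ with the following property. Let $d\ge1$, and let
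$p:\Z^d\to[0,1]$ have finite support and sum $S\ge2$. Then oriented percolation with
bond probabilities $p_y$, and the contact process with infection rates $p_y$,
survive from the origin with probability at least $1-C\sqrt{\log S/S}$.

In particular, for every $p:\Z^d\to[0,1]$ with $\sum_yp_y=\infty$, the survival
probability of either model truncated at range $m$ tends to $1$ as $m\to\infty$.
\end{corollary}

The last statement also covers infection rates larger than $1$, since replacing
$p_y$ by $\min\{p_y,1\}$ keeps a divergent sum divergent.

Our second application is to the contact process on a $\Delta$-regular graph $G$,
with infection rate $\la/\Delta$ along each edge. We allow $G$ to be directed, in
which case all in- and out-degrees are $\Delta$, and `connected' refers to the
underlying undirected graph; multiple edges are not allowed. Let $\lac(G)$ be the
infimum of those $\la$ for which the infection can survive. It is classical that
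$\lac(G)\to1$ along certain sequences of graphs with growing degrees. This was
proved for $\Z^d$ by Holley and Liggett~\cite{HL} and Griffeath~\cite{Grif}, whose
second moment arguments need transience; for spread-out lattices by Bramson,
Durrett and Swindle~\cite{BDS}; and for regular trees by Pemantle~\cite{Pem}. It
turns out that no assumption on the graphs is needed.

\begin{theorem}\label{th_reg}
Let $G$ be an infinite connected $\Delta$-regular graph, $\Delta\ge2$. Then for
every $\la\ge1$ and every vertex $x$,
\[
 1-\frac1\la-306\sqrt{\frac{\log\Delta}{\Delta}}\le\theta_x(\la)\le1-\frac1\la .
\]
Furthermore, as $\Delta\to\infty$,
\begin{equation}\label{sup}
 \sup_G\lac(G)=1+\Theta\bigl(\sqrt{\log\Delta/\Delta}\bigr),
\end{equation}
where the supremum is over all such graphs, or over the undirected ones.
\end{theorem}

For comparison, it is shown in~\cite{HST} that bond percolation on a transitive
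graph of superlinear growth has critical probability $O(1/\Delta)$, and Jahnel,
L\"uchtrath and M\"onch~\cite{JLM} deduce survival of the contact process from bond
percolation. Theorem~\ref{th_reg} cannot be reached in this way: a connected regular
graph of large degree may have critical probability $1$.

There is a corresponding result for finite graphs. Let $\tau$ be the time at which
the infection dies out, when every vertex is infected initially.

\begin{theorem}\label{th_fin}
Let $G$ be a connected $\Delta$-regular graph with $n$ vertices, $\Delta\ge2$, and
let $t\ge0$. If $\la<1$, then $\Pr(\tau>t)\le ne^{-(1-\la)t}$. If
$1-1/\la\ge600\sqrt{\log\Delta/\Delta}$, then
\[
 \Pr(\tau\le t)\le(\la t+2)\exp\bigl(-(1-1/\la)^2n/600\bigr).
\]
\end{theorem}

The first statement is standard. Exponentially long survival was proved by Ganesh,
Massouli\'e and Towsley~\cite{GMT} under an expansion condition, and by Mountford,
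Mourrat, Valesin and Yao~\cite{MMVY} on all connected graphs of bounded degree when
the rate per edge exceeds the critical rate for $\Z$. For regular graphs,
Theorem~\ref{th_fin} lowers this rate from a constant to $(1+o(1))/\Delta$.

We compare with a branching random walk, as in the analysis of line-of-sight percolation by Bollob\'as,
Janson and Riordan~\cite{BJR}. Their graph contains dense clumps, which spoil the
usual branching approximation. By exploring a whole clump in one step they recover a
branching random walk, and they then pass to an infinite cluster by comparing a
fixed array of squares with oriented percolation in the plane. Here there are no
squares, and clumps may form at arbitrarily many scales. We therefore renormalize
repeatedly. A clump lives for a time that is exponential in its size.
During this time it moves and reproduces at least as well as a particle of a
slightly supercritical branching random walk, whose steps are far more spread out
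than the original ones. These new particles form much larger clumps, and so on.
A repeated renormalization in a similar spirit was carried out by Athreya and
Swart~\cite{AS} on the hierarchical group, where the blocks are given in advance.
We shall not define blocks at all. Instead we count clumps by applying a concave
`cap' to a local density of particles.

\section{Proofs}

\subsection{Upper bounds on survival}

In oriented percolation, the number of sites reached at time $t$ is dominated by a
Galton--Watson process with Poisson offspring of mean $\la$. In the contact process,
the number of infected sites is dominated by a birth and death process with rates
$\la$ and $1$ per individual. Hence $\theta_x(\la)\le\phi(\la)$. Taking expectations
in the second comparison gives the first statement of Theorem~\ref{th_fin}.

For the lower bound in \eqref{sup} we explore one clump at a time, as in~\cite{BJR}.
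Take disjoint complete graphs on $\Delta+1$ vertices, indexed by $i\in\Z$, which we
call \emph{blocks}. Delete one edge $x_iy_i$ from each, and add the edges
$y_ix_{i+1}$. The resulting graph is connected and $\Delta$-regular. Let
$\la=1+\eps$, where $\eps=\sqrt{\log\Delta/\Delta}$.

On a complete graph with $\Delta+1$ vertices, the number of infected vertices moves
from $i$ to $i+1$ at rate $\la i(\Delta+1-i)/\Delta$, and to $i-1$ at rate $i$. Starting
from one vertex, the expected time spent in state $l+1$ is therefore
$(l+1)^{-1}\prod_{i<l}\la(1-i/\Delta)$. So the expected infected time, summed over
all vertices, is
\[
 I=\sum_{l=0}^{\Delta}\prod_{i=0}^{l-1}\la\Bigl(1-\frac i\Delta\Bigr)
 \le\sum_{l=0}^\Delta e^{\eps l-l(l-1)/(2\Delta)}
 \le(\Delta+1)e^{(\eps^2\Delta+1)/2}=O(\Delta^{3/2}).
\]
A given vertex is infected for expected time at most
$1+\la I/\Delta=O(\Delta^{1/2})$.

For a finite set $A$, run the process from $A$ with infections between blocks
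suppressed, and let $W(A)$ be the expected number of attempts at such infections.
We have just seen that $W(\{y\})=O(\Delta^{-1/2})\le1/2$ for large $\Delta$.
By the usual graphical representation, $W(A\cup\{y\})\le W(A)+1/2$. Hence, if
$\xi_t$ is the infected set in the true process and $Z_t$ is the number of attempts
between blocks up to time $t$, then $W(\xi_t)+Z_t/2$ is a supermartingale. Thus
$Z_t$ is almost surely bounded, so the infection stays in a finite set and dies out.
This graph therefore has $\lac\ge1+\sqrt{\log\Delta/\Delta}$.

\subsection{The lower bound on survival}\label{ss_low}

In this subsection we assume that $\norm P\le\delta$ and that
$K\ge\max\{2,1/\delta\}$ is an integer; the assumption on $P^t$ will be used only at
the end. Write $\phi=\phi(\la)$, and suppose that $\ga$ satisfies
\begin{equation}\label{ga}
 17\sqrt{\delta\log K}\le\ga\le\phi/18 .
\end{equation}
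It follows that $\la>1$, $K>10^4$ and $1/K\le\ga\le1/18$. We write $y\wedge c$ for
$\min\{y,c\}$. Inequalities between functions on $V$, and real functions applied to
them, are understood pointwise.

To treat the two models together we make time discrete. For oriented percolation,
set $N=1$. For the contact process, let $N\ge1/\ga$ be an even integer, put $h=1/N$,
and consider the oriented percolation in which $(x,t)$ is joined to $(y,t+1)$ with
probability $1-e^{-hP(x,y)}$, and to $(x,t+1)$ by an additional bond with probability
$1-h/\la$. Started from a finite set, this is a Markov chain on the finite subsets of
$V$, whose jump probabilities are $h/\la$ times the rates of the contact process, up
to $O(h^2)$. As the contact process does not explode, the state after
$\lceil N\la t\rceil$ steps converges in distribution to its state at time $t$ when
$N\to\infty$. Our bounds will not depend on $N$.

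We shall run time backwards. Let $A_0=V$ and, using a new layer of bonds at each
step, let $A_{t+1}$ be the set of sites from which an open bond leads into $A_t$.
Then $A_t$ is distributed as the set of sites at which an open path of length $t$
starts. In particular, $\Pr(x\in A_t)$ decreases to the survival probability from
$x$. Given that $A_t=A$, the events $x\in A_{t+1}$ are independent; write $p_x(A)$
for their probabilities.

Our first task is to remove the randomness. A \emph{field} $w$ assigns to each
$x\in V$ a continuous function $w_x(\zeta)\ge0$ of $\zeta\in[0,1]^V$, depending on
finitely many coordinates. Thus $w(\zeta)$ is a function on $V$. We abbreviate
$w(\one_A)$ to $w(A)$. Say that $w$ has \emph{distortion} at most $\kappa$ if each
$w_x$ is continuously differentiable, and
\[
 0\le\partial_zw_x(\zeta)\le e^\kappa\,\partial_zw_x(\zeta')
\]
whenever $\zeta$ and $\zeta'$ agree outside the coordinate $z$. Define
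$\Psi(A)\in[0,1]^V$ by
\[
 \Psi_x(A)=\frac{p_x(A)}{p_x(A)+e^\ga(1-p_x(A))},
\]
and note that
\begin{equation}\label{psi}
 e^{-\ga}p_x\le\Psi_x\le p_x\qquad\text{and}\qquad 1-\Psi_x\le e^\ga(1-p_x).
\end{equation}
The next lemma combines Lindeberg's device of replacing one variable at a time with
the `certainty equivalent' of utility theory; see Pratt~\cite{Pratt}.

\begin{lemma}\label{l_noise}
If $w$ has distortion at most $\ga$, then
$\E\bigl(w(A_{t+1})\mid A_t\bigr)\ge w(\Psi(A_t))$.
\end{lemma}

\begin{proof}
Let $U$ be $w_x$ as a function of a single coordinate, the others being fixed
anywhere in $[0,1]$. If $q=p/(p+e^\ga(1-p))$, then
\begin{align*}
 pU(1)+(1-p)U(0)-U(q)&=p\bigl(U(1)-U(q)\bigr)-(1-p)\bigl(U(q)-U(0)\bigr)\\
 &\ge\bigl(p(1-q)-e^\ga(1-p)q\bigr)\min U'=0.
\end{align*}
So we may replace the independent indicators of the events $z\in A_{t+1}$ by the
numbers $\Psi_z(A_t)$, one by one, without increasing the expectation.
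\end{proof}

A \emph{chain of length $\ell$ from $u$ to $u'$} is a sequence of fields
$w^1,\ldots,w^\ell$, its \emph{members}, such that, with $w^0=u$,
\[
 w^{i-1}(A)\le w^i(\Psi(A))\quad(1\le i\le\ell)
 \qquad\text{and}\qquad w^\ell(A)\le u'(A)
\]
for every $A\subset V$. Three properties are immediate. A chain remains a chain if
we decrease $u$. Chains from $u$ to $u'$ and from $u'$ to $u''$ may be concatenated.
Finally, if $\CC$ is a chain from $u$ to $u'$ and $F$ is an order preserving map on
non-negative functions, then applying $F$ to every member gives a chain $F(\CC)$
from $F(u)$ to $F(u')$. By Lemma~\ref{l_noise}, if the members of a chain have
distortion at most $\ga$, then
\begin{equation}\label{sub}
 \E\,u'(A_{t+\ell})\ge\E\,u(A_t)\qquad\text{for every }t\ge0.
\end{equation}

The maps $F$ will be built from non-negative matrices, which do not increase
distortion, and from the following functions. Given $0<a<c\le2a$ and
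$L\ge1/(c-a)$, the \emph{cap} with parameters $(a,c,L)$ is
\[
 f(y)=\begin{cases}y,&0\le y\le a,\\ a+(1-e^{-L(y-a)})/L,&y\ge a.\end{cases}
\]
It is increasing and concave, $f'\le1$, and $\log f'$ is $L$-Lipschitz. Call
$\beta=e^{-L(c-a)}$ its \emph{loss}. We have
\begin{equation}\label{cap}
 y\wedge a\le f(y)\le y\wedge c\qquad\text{and}\qquad f(y\wedge c)\ge(1-\beta)f(y),
\end{equation}
the latter because $f(y)-f(c)\le\beta/L\le\beta a$ for $y\ge c$.

For a matrix $D$ and a number $B$, say that $w$ has \emph{slope at most $BD$} if
there is a stochastic matrix $M$, which is a polynomial in $P$, such that
$\partial_zw_x\le B\,(MD)(x,z)$ for all $x$ and $z$. In this case, changing one
coordinate changes $w_x$ by at most $B\norm D$. By the chain rule, applying a cap
preserves this bound on the slope, and
\begin{equation}\label{dist}
 \text{increases the distortion by at most }LB\norm D.
\end{equation}
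Thus the more spread out a field is, the sharper the cap that we can afford, and the
smaller its loss.

Let $v_0$ be the field $\zeta\mapsto P\zeta$. (From now on a numerical subscript on
a field denotes a scale, not a site.) Our next lemma says that, below a certain
density, $v_0$ grows like the density of a supercritical branching random walk.

\begin{lemma}\label{l_start}
There is a chain of length $N$ from $(1+\ga)Q\bigl(v_0\wedge(\phi-13\ga)\bigr)$ to
$v_0$ whose members have slope at most $2P$ and distortion at most $\ga/8$. Here
$Q=P$ for oriented percolation, while for the contact process $Q=R^N$, where
$R=(1-r)I+rP$ for some $r$ with $h/2\le r\le h$.
\end{lemma}

\begin{proof}
Let $b=\phi-8\ga$. Given $A$, write $v=v_0(A)$ and $g=v\wedge b$.

For oriented percolation, $p_x(A)=1-e^{-\la v(x)}$. With $\sigma=b/\phi$, the
binomial series gives
\[
 1-e^{-\la b}=1-(1-\phi)^\sigma\ge\sigma\phi+\sigma(1-\sigma)\phi^2/2=(1+4\ga)b .
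\]
By concavity $p_x(A)\ge(1+4\ga)g(x)$, so by \eqref{psi}
\begin{equation}\label{op}
 \Psi(A)\ge(1+\ga)g.
\end{equation}
Applying $P$, we see that the single field $v_0$ forms a suitable chain.

Turning to the contact process, if $x\notin A$ then
$p_x(A)=1-e^{-hv(x)}\ge(1-\ga)hg(x)$. If $x\in A$, then
$1-\Psi_x(A)\le e^\ga h/\la\le h(1/\la+2\ga)=h(1-b-6\ga)$. Hence
\begin{equation}\label{cp}
 \Psi(A)\ge(1-h+6\ga h)\one_A+(1-2\ga)hg .
\end{equation}
Put $\rho=1+4\ga h$ and $s=(1-2\ga)h/\rho$. Applying $P$ to \eqref{cp} gives
\[
 v_0(\Psi(A))\ge\rho\bigl((1-s)v+sPg\bigr).
\]
Let $f$ be the cap with parameters $(b-5\ga,\,b-4\ga,\,\ga/(8\delta))$. By
\eqref{ga}, its loss satisfies $\beta\le K^{-36}\le\ga$. For $0\le i\le N$ set
$y^i=f(\rho^{-i}v_0)$. Since $\rho^{-i}b\ge e^{-4\ga}b\ge b-4\ga$, \eqref{cap} gives
$f(\rho^{-i}g)\ge(1-\beta)y^i(A)$. So, by the concavity of $f$, for $i<N$ we have
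\[
 y^{i+1}(\Psi(A))\ge(1-s)y^i(A)+s(1-\beta)Py^i(A)=(1-s\beta)Ry^i(A),
\]
where $r=s(1-\beta)/(1-s\beta)$ lies between $h/2$ and $h$. Define
\[
 w^i=\rho^N(1-s\beta)^{N-i}R^{N-i}y^i .
\]
Then $w^{i-1}(A)\le w^i(\Psi(A))$ and $w^N\le v_0$. Also
$w^0\ge(1+\ga)Q\bigl(v_0\wedge(b-5\ga)\bigr)$, because $\rho(1-s\beta)\ge1+3\ga h$.
As $\rho^N\le2$, each $w^i$ has slope at most $2P$, and by \eqref{dist} its distortion
is at most $\ga/8$.
\end{proof}

We now pass from one scale to the next. Let $k=K^8$, and for $j\ge0$ set
\[
 T_j=k^j,\qquad \mu_j=1+2^{-j}\ga,\qquad c_j=\phi-17\ga+2^{2-j}\ga,
\]
\[
 B_j=2\mu_0\cdots\mu_{j-1}\le3,\qquad \kappa_j=(5/8-2^{-j-1})\ga .
\]
Let $f_j$ be the cap with parameters $(a_j,c_j,L_j)$, where $a_j=c_j-2^{-j}\ga$ and
$L_j=8^j\ga/(24\delta)$. By \eqref{ga}, its loss is
$\beta_j=\exp(-4^j\ga^2/(24\delta))\le K^{-12\cdot4^j}$, so
$2k\beta_j\le2^{-j-1}\ga$. It follows that
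\begin{equation}\label{par}
 \mu_j(1-\beta_j)^{k-1}\ge\mu_{j+1},\qquad\text{and also}\qquad
 a_j=c_{j+1}+2^{-j}\ga\ge\mu_{j+1}c_{j+1}.
\end{equation}
Starting from $v_0$, define fields
\[
 u_j=f_j(v_j)\qquad\text{and}\qquad v_{j+1}=Q^{T_{j+1}}u_j .
\]
One may think of $u_j$ as marking the clumps of scale $j$, and of $v_{j+1}$ as the
density of these clumps. By \eqref{cap} and induction,
\begin{equation}\label{full}
 u_j(V)\ge c_{j+1}\qquad\text{and}\qquad u_j(\emptyset)=0 .
\end{equation}
Let $D_0=P$, and $D_j=Q^{T_j}P$ for $j\ge1$. All that we need to know about the
random walk is that
\begin{equation}\label{spread}
 \norm{D_j}\le16^{-j}\delta .
\end{equation}

\begin{lemma}\label{l_step}
Suppose that \eqref{spread} holds at the scales $0,\ldots,j$. Then there is a chain of
length $NT_{j+1}$ from $\mu_{j+1}(v_{j+1}\wedge c_{j+1})$ to $u_j$ whose members have
slope at most $B_{j+1}D_j$ and distortion at most $\kappa_{j+1}$.
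\end{lemma}

\begin{proof}
We use induction on $j$. Write $H=Q^{T_j}$. There is a chain $\CC$ of length $NT_j$
from $\mu_jH(v_j\wedge c_j)$ to $v_j$, whose members have slope at most $B_jD_j$ and
distortion at most $\kappa_j$. Indeed, for $j=0$ this is Lemma~\ref{l_start}. For
$j\ge1$ we apply $H$ to the chain obtained at scale $j-1$, noting that polynomials in
$P$ commute.

The chain $f_j(\CC)$ ends at $u_j$, and its starting field may be bounded from below
in two ways. By Jensen's inequality and \eqref{cap},
\begin{equation}\label{move}
 f_j\bigl(\mu_jH(v_j\wedge c_j)\bigr)\ge Hf_j(v_j\wedge c_j)\ge(1-\beta_j)Hu_j .
\end{equation}
Since $v_j\wedge c_j\ge u_j$, we also have
\begin{equation}\label{grow}
 f_j\bigl(\mu_jH(v_j\wedge c_j)\bigr)\ge f_j(\mu_jHu_j).
\end{equation}
The first bound lets the clumps move, with a very small chance of death, and the
second lets them reproduce. We shall use the first $k-1$ times, and then the second
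once.

For $1\le i\le k$, let $F_i$ be the order preserving map
\[
 F_i(y)=f_j\bigl(\mu_j(1-\beta_j)^{i-1}H^iy\bigr).
\]
By \eqref{move}, $F_i(f_j(\CC))$ is a chain from $F_{i+1}(u_j)$ to $F_i(u_j)$ when
$i<k$. By \eqref{grow}, $f_j(\CC)$ is a chain from $F_1(u_j)$ to $u_j$. Concatenating
these $k$ chains, we obtain one of length $NT_{j+1}$ from $F_k(u_j)$ to $u_j$. Now
$H^ku_j=v_{j+1}$, so by \eqref{par} and \eqref{cap}
\[
 F_k(u_j)\ge f_j(\mu_{j+1}v_{j+1})\ge\mu_{j+1}(v_{j+1}\wedge c_{j+1}).
\]

Each member of the new chain is $f_j(w)$ or $F_i(f_j(w))$ for some member $w$ of
$\CC$. It is obtained from $w$ by at most two applications of $f_j$, one stochastic
matrix, and one scalar factor not exceeding $\mu_j$. Hence its slope is at most
$B_{j+1}D_j$, and by \eqref{dist} and \eqref{spread} its distortion is at most
\[
 \kappa_j+2\cdot3L_j\norm{D_j}\le\kappa_j+2^{-j-2}\ga=\kappa_{j+1}. \qedhere
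\]
\end{proof}

\begin{corollary}\label{c_surv}
If \eqref{spread} holds for every $j$, then $\Pr(x\in A_t)\ge\phi-17\ga$ for all
$x$ and $t$.
\end{corollary}

\begin{proof}
As $u_{j+1}\le v_{j+1}\wedge c_{j+1}$, Lemma~\ref{l_step} gives a chain from $u_{j+1}$
to $u_j$ for every $j$, with all distortions less than $\ga$. Let
$t=N(T_1+\cdots+T_j)$. Concatenating the chains from $u_j$ down to $u_0$, and using
\eqref{sub} and \eqref{full}, we find that
\[
 \E\,u_0(A_t)\ge u_j(V)\ge\phi-17\ga .
\]
Let $g=v_0(A_t)\wedge(\phi-8\ga)$, so $g\ge u_0(A_t)$. By \eqref{psi},
\[
 \Pr(x\in A_t)\ge\Pr(x\in A_{t+1})\ge\E\,\Psi_x(A_t).
\]
For oriented percolation, \eqref{op} now gives $\Pr(x\in A_t)\ge\E\,g(x)$. For the
contact process, \eqref{cp} gives $(1-6\ga)\Pr(x\in A_t)\ge(1-2\ga)\E\,g(x)$, and the
same conclusion follows. This proves the result for arbitrarily large $t$, and hence
for all $t$.
\end{proof}

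\begin{proof}[Proof of Theorem~\ref{th_main}]
Let $\ga=17\sqrt{\delta\log K}$. If $\phi<18\ga$ then the lower bound is trivial, so we
may assume \eqref{ga}. It suffices to check \eqref{spread} for $j\ge1$: we then apply
Corollary~\ref{c_surv}, letting $N\to\infty$ at each fixed time in the case of the
contact process.

For oriented percolation, $\norm{D_j}\le K/\sqrt{T_j}$. For the contact process,
$D_j=\E\,P^{X+1}$, where $X$ is binomial with parameters $NT_j$ and $r$. Since
$\E\bigl(1/(X+1)\bigr)\le1/(NT_jr)\le2/T_j$, Jensen's inequality gives
$\norm{D_j}\le K\sqrt{2/T_j}$. In either case
$\norm{D_j}\le2K^{1-4j}\le16^{-j}/K\le16^{-j}\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_trunc}]
We use the following case of the Kolmogorov--Rogozin inequality~\cite{Rog}. There is an
absolute constant $C_0$ such that, if $t$ independent real random variables take no
value with probability more than $1/2$, then their sum takes no value with probability
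more than $C_0/\sqrt t$. This applies to $\Z^d$, which is isomorphic to a subgroup of
$\RR$.

By taking $C$ large we may assume that $S$ is large, and in particular that
$S\ge C_0$. Apply Theorem~\ref{th_main} with $P(x,x+y)=p_y/S$, $\la=S$, $\delta=1/S$ and
$K=\lceil S\rceil$. As $p_y\ge1-e^{-p_y}$, and $\phi(S)\ge1-1/S$ in both models, the first
statement follows. For the second, apply the first to the restriction of $p$ to
$\{|y|\le m\}$.
\end{proof}

\subsection{Regular graphs}

Let $G$ be a connected $\Delta$-regular graph with $n\le\infty$ vertices, and let $P$
be the transition matrix of simple random walk on $G$, which is doubly stochastic. We
consider the contact process, with $\delta=1/\Delta$ and $K=\Delta$, and with $Q=R^N$ as
in Lemma~\ref{l_start}. The following estimates are of a standard type going back to
Nash; we include the proof because $G$ may be directed.

\begin{lemma}\label{l_walk}
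For every integer $T\ge1$ we have $\norm{Q^T}\le\max\{2/n,\,6\sqrt{\Delta/T}\}$.
If $n$ is finite, then $|Q^T(x,y)-1/n|\le e^{-T/(8n^3)}$ for all $x$ and $y$.
\end{lemma}

\begin{proof}
For a finitely supported function $g$, the difference
$\norm g_2^2-\norm{Rg}_2^2$ is the sum over $x$ of the variance of $g$ under
$R(x,\cdot)$. As $r\le1/2$, it follows that
\begin{equation}\label{energy}
 \norm g_2^2-\norm{Rg}_2^2\ge\frac r{2\Delta}\sum_{x\to y}(g(x)-g(y))^2 ,
\end{equation}
where the sum is over directed edges. By the Cauchy--Schwarz inequality, if $g$ changes
by $\eta$ along an undirected path with $l$ edges, then this sum is at least
$\eta^2/l$.

Take $g=R^i(\cdot,y)$, which has sum $1$. Let $\alpha_i=\norm g_2^2$ and
$\omega=\max g\ge\alpha_i$. If $\alpha_i\ge2/n$, then $g\le\omega/2$ at some vertex, and a
shortest path from a maximum of $g$ to such a vertex has at most $2/\omega$ edges. So
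$\alpha_{i+1}\le\alpha_i-r\alpha_i^3/(16\Delta)$, which implies that
$\alpha_{i+1}^{-2}\ge\alpha_i^{-2}+r/(8\Delta)$. Since $\alpha_i$ is decreasing,
\[
 \alpha_i\le\max\bigl\{2/n,\ \sqrt{8\Delta/(ri)}\bigr\}.
\]
Reversing the edges gives the same bound for the rows of $R^i$, and hence, by
Cauchy--Schwarz, for $\norm{R^{2i}}$. Taking $i=NT/2$, so that $ri\ge T/4$, proves the
first statement.

If $n$ is finite and $g$ has sum $0$, then the sum in \eqref{energy} is at least
$(\max g-\min g)^2/n\ge\norm g_2^2/n^2$. Hence
$\norm{Q^Tg}_2\le e^{-rNT/(4\Delta n^2)}\norm g_2$. Now take $g=\one_{\{y\}}-1/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_reg}]
As before, we may assume \eqref{ga}, with $\ga=17\sqrt{\log\Delta/\Delta}$. For $j\ge1$,
Lemma~\ref{l_walk} gives
$\norm{D_j}\le\norm{Q^{T_j}}\le6\Delta^{1/2-4j}\le16^{-j}/\Delta$. Thus
Corollary~\ref{c_surv} applies, and letting $N\to\infty$ we obtain the lower bound on
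$\theta_x(\la)$. The upper bound in \eqref{sup} follows, and the remaining assertions
were proved at the start of the section.
\end{proof}

On a finite graph we stop at the scale at which the walk has mixed, and treat the
whole graph as one last clump.

\begin{proof}[Proof of Theorem~\ref{th_fin}]
Let $\phi=1-1/\la$ and $\ga=\phi/34$, so that \eqref{ga} holds; in particular
$n\ge\Delta>10^4$. Let $m\ge1$ be minimal with $T_m\ge n^4$. For $1\le j<m$ we have
$n>\Delta^{2j}$, so Lemma~\ref{l_walk} gives \eqref{spread}. Thus we may apply
Lemma~\ref{l_step} with $j=m-1$.

Since $2^m\le2n$ and $\ga\ge1/n$, we have $1-1/\mu_m\ge1/(4n^2)\ge ne^{-n/8}$. So, by
Lemma~\ref{l_walk}, every entry of $\mu_mQ^{T_m}$ is at least $1/n$. Writing $\bar u$
for the average of $u_{m-1}$ over the vertices, this shows that $\mu_mv_m\ge\bar u$.
Averaging the chain of Lemma~\ref{l_step} over the vertices therefore gives a chain of
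length $\ell=NT_m$ from $\bar u\wedge c_m$ to $\bar u$. Its members have distortion at
most $5\ga/8$. As stochastic polynomials in $P$ are doubly stochastic, their partial
derivatives are at most $3/n$.

Apply the function $y\mapsto1-e^{-Ly}$ to this chain, where $L=\ga n/8$. As in
\eqref{dist}, the distortions increase by at most $3L/n=3\ga/8$, so \eqref{sub} gives
\[
 \E\,e^{-L\bar u(A_{t+\ell})}\le\E\,e^{-L(\bar u(A_t)\wedge c_m)}
 \le\E\,e^{-L\bar u(A_t)}+e^{-Lc_m}.
\]
Using \eqref{full} and $c_m\ge\phi/2$, we conclude that
\[
 \Pr(A_{i\ell}=\emptyset)\le\E\,e^{-L\bar u(A_{i\ell})}\le(i+1)e^{-Lc_m}
 \le(i+1)e^{-\phi^2n/544}.
\]
The left-hand side is the probability that there is no open path of length $i\ell$.
Taking $i=\lceil\la t\rceil$ and letting $N\to\infty$ completes the proof.
\end{proof}

\section{Discussion and variants}

In line-of-sight percolation, the clumps raise the limiting critical expected degree
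from $1$ to $4\log(3/2)$; see~\cite{BJR}. In Theorem~\ref{th_reg} the graph may be made
up almost entirely of cliques, and yet the limit is $1$. The difference is that an
infection can return to a vertex that it has visited, so a clump is never used up.
Clumps do affect the error term. For the spread-out lattice in one dimension,
$\lac-1$ has order $\Delta^{-2/3}$ by~\cite{BDS}, so the chain of blocks in Section~2.1 is
a worse environment for the infection. We do not know the best constant in \eqref{sup}.

\medskip
Some assumption on the powers of $P$ is needed in Theorem~\ref{th_main}, as a disjoint
union of large complete graphs shows. However, polynomial decay is much more than the
proof requires. Inequality \eqref{par} still holds if, at scale $j$, we replace $k$ by
$k_j=K^{8\cdot4^j}$, setting $T_{j+1}=k_jT_j$. Then $\log T_j\ge4^j\log K$ for $j\ge1$.
So for oriented percolation, say, the conclusion of Theorem~\ref{th_main} holds whenever
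$\norm P\le\delta$ and
\[
 \norm{P^t}\le\delta\,(\log K/\log t)^2\qquad\text{for all }t\ge K.
\]

\medskip
Another variant is the branching random walk in which a site holds at most $M$
particles, further births there being suppressed. Bertacchi and Zucca~\cite{BZ} showed,
for certain classes of graphs, that its critical value for global survival tends to that
of the unrestricted walk as $M\to\infty$. By Theorem~\ref{th_reg}, this holds on every
infinite connected regular graph. Indeed, replace each vertex by $M$ copies, and each
edge by a complete bipartite graph. The numbers of infected copies in the contact process
on the new graph are dominated by the restricted walk. So the critical total birth rate
of the latter is $1+O(\sqrt{\log M/M})$, uniformly in the graph.

\medskip
Finally, it is natural to ask whether the lower bound in Theorem~\ref{th_reg} holds for
every infinite connected locally finite graph of \emph{minimum} degree $\Delta$, still
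with rate $\la/\Delta$ per edge. Our argument does not show this, because the random walk
may linger for a very long time near a few vertices of huge degree. Such vertices ought to
help the infection, but the fields used here take no account of this.

\end{document}
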